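\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\AH}{{\rm AH}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sV}{{\mathsf V}}

\title{Breuil--Pa\v{s}k\={u}nas representations in the cohomology of the first Drinfeld covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be an unramified extension of ${\mathbb Q}_p$ with $p$ odd, and let $\rb$ be a generic irreducible two dimensional mod $p$ representation of ${\rm Gal}(\overline F/F)$. We prove that every supersingular representation of ${\rm GL}_2(F)$ attached to $\rb$ by Breuil and Pa\v{s}k\={u}nas occurs, paired with $\rb$, in the mod $p$ \'etale cohomology of the first covering of Drinfeld's half plane. For irreducible $\rb$ this gives the geometric interpretation asked for by Colmez, Dospinescu and Nizio\l. The proof is local. It rests on a presentation of a component of this cohomology by compactly induced representations.
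\end{abstract}

\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime, let $F$ be the unramified extension of ${\mathbb Q}_p$ of degree $f$, let $G={\rm GL}_2(F)$ and ${\mathcal G}_F={\rm Gal}(\overline F/F)$. Let $\rb$ be an irreducible two dimensional representation of ${\mathcal G}_F$ over $\Fb$ which is generic in the sense of \cite{BP}. We twist it so that $\det\rb$ is trivial on $p\in F^\times$. It is then defined over the field $k$ with $p^{2f}$ elements.

Breuil and Pa\v{s}k\={u}nas attach to $\rb$ a family of irreducible admissible supersingular representations of $G$. For $f=1$ the family has one member. For $f>1$ it is infinite: one chooses a {\it diagram}, which depends on parameters, and extends it in a non-canonical way to a representation of $G$. The construction involves no geometry, and $\rb$ enters only through its set of weights.

There is also a canonical $G$-representation attached to $\rb$. Let ${\mathcal M}$ be the first covering in Drinfeld's tower, divided by the central element $p\in G$. Put $C={\mathbb C}_p$ and
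$$\Pi(\rb)=\Hom_{{\mathcal G}_F}\big(\rb,H^1_{\rm \acute et}({\mathcal M}_C,k(1))\big)^\vee ,$$
where $\vee$ denotes the continuous dual. Colmez, Dospinescu and Nizio\l{} \cite{CDN} studied these representations at all levels of the tower. For $F={\mathbb Q}_p$ and $p>3$ they showed, using global methods and the $p$-adic Langlands correspondence, that one obtains successive extensions of the supersingular representation corresponding to $\rb$. (The first covering over ${\mathbb Q}_p$ had been studied before by Pan \cite{Pan}.) For $F\ne{\mathbb Q}_p$ they proved finite presentation, and non-admissibility for some Galois representation. Following a remark of Dotto and Emerton, they raised in their introduction the problem of linking these objects with those of \cite{BP}, so as to give the latter a geometric meaning.

Scholze's local-global compatibility theorem \cite{Sch} provides such a link for representations of global origin. These do not exhaust the family: under the hypotheses of Dotto and Le \cite{DL}, their diagrams all have the same parameters. In this paper we treat the entire family.\\

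{\bf Theorem A:} {\it Every Breuil--Pa\v{s}k\={u}nas representation $\pi$ attached to $\rb$ is a quotient of $\Pi(\rb)\otimes_k\Fb$. More precisely, there is a character $\theta$ of the covering group, depending only on $\rb$, such that the corresponding direct summand $\Pi(\rb)_\theta$ satisfies
$$\dim_{\Fb}\Hom_G(\Pi(\rb)_\theta,\pi)=1$$
for all these $\pi$.}\\

Theorem A is deduced from a presentation of $\Pi(\rb)_\theta$. Let $K={\rm GL}_2(\cO_F)$. We will define twisted symmetric powers $S_0,\ldots,S_{2f-1}$ of the standard representation of ${\rm GL}_2({\mathbb F}_{p^f})$. We will also define a finite dimensional representation $M$ of this group, as the kernel of an explicit operator on the Witt vector cohomology of the Drinfeld curve.\\

{\bf Theorem B:} {\it There are exact sequences of smooth $G$-representations
$$R\longrightarrow\ind_K^GM^\vee\longrightarrow\Pi(\rb)_\theta\longrightarrow0,$$
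$$0\longrightarrow\bigoplus_{i=0}^{f-1}\ind_K^GS_i\longrightarrow R\longrightarrow\bigoplus_{i=f}^{2f-1}\ind_K^GS_i\longrightarrow0.$$}

{\bf Corollary C:} {\it If $f>1$ then, for every $\rb$ as above, $\Pi(\rb)\otimes_k\Fb$ has infinitely many pairwise non-isomorphic irreducible admissible supersingular quotients. It has infinite length and is not admissible.}\\

Here is an outline of the argument. By Kummer theory, the classes in question are the global sections of a sheaf of principal units modulo $p$-th powers on the tree of projective lines. We write such a unit as a product of $2f$ Artin--Hasse exponentials. Raising to the $p$-th power shifts these coordinates cyclically and multiplies them by powers of $p$. We choose $\theta$ so that the exponents are $0$ or $1$ at the even vertices of the tree. At the odd vertices they are then the digits of $\rb$. The even vertices contribute the generators $M^\vee$. The relations coming from the odd vertices factor through the nodes, hence through principal series of ${\rm GL}_2({\mathbb F}_{p^f})$. They hold in $\pi$ because the weights of $\rb$ occur in the diagram only in its socle, and this is why the parameters play no role.

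The study of nearby cycles through the filtration on units goes back to Bloch and Kato \cite{BK}, and it underlies the finite presentation theorem of \cite{CDN}. Artin--Hasse coordinates on tame eigenspaces of units were used for local fields in \cite{DDR}. The action of ${\rm SL}_2({\mathbb F}_{p^f})$ on the crystalline cohomology of the Drinfeld curve was studied in \cite{HJ}.

We do not treat reducible $\rb$, ramified $F$ or the higher coverings. Of the first arrow in Theorem B we compute only the part needed for Theorem A.\\

{\bf Notations:} Put $q=p^f$ and $Q=q^2$. Let $E/F$ be the unramified quadratic extension, with residue field $k$ and absolute Galois group ${\mathcal G}_E$. Put $\Gamma={\rm GL}_2({\mathbb F}_q)=K/K_1$. Let $I\subset K$ be the upper triangular Iwahori subgroup, let $I_1$ be its pro-$p$ Sylow subgroup, and let $g_0=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. The central element $p$ acts trivially on all representations, and $\ind_K^G$ means compact induction from $Kp^{\mathbb Z}$. We write $\Sym^r$ for the symmetric powers of the standard representation of $\Gamma$, with $\Sym^{-1}=0$.

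The indices $i,j$ are read modulo $2f$. Let $\kappa_j$ be the automorphism $x\mapsto x^{p^{-1-j}}$ of $k$, so that $\kappa_{-1}={\rm id}$ and $\kappa_j^p=\kappa_{j-1}$. As a superscript, $\kappa_j$ denotes a Frobenius twist. We also view $\kappa_j$ and $\nu_j=\kappa_j\kappa_{j+f}$ as characters of $k^\times$. Thus $\nu_{-1}$ is the norm to ${\mathbb F}_q^\times$. Fix $\varpi$ with $\varpi^{Q-1}=-p$. Characters of $k^\times$ are regarded as characters of the inertia group via $g\mapsto g(\varpi)/\varpi$.

\section{Weights and diagrams}

We recall what we need from \cite{BP}. We then define $\theta$ and the $S_i$, and locate the weights of $\rb$ in the $S_i$.

\subsection{The representations of Breuil and Pa\v{s}k\={u}nas}

A {\it section} is a subset $J\subset{\mathbb Z}/2f$ containing exactly one of $j$, $j+f$ for each $j$. A {\it weight} is an irreducible representation of $\Gamma$. Given a section $J$, any weight can be written uniquely as
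$$\tau=(\eta\circ\det)\otimes\bigotimes_{j\in J}(\Sym^{d_j-1})^{\kappa_j}\qquad\mbox{with }1\le d_j\le p.$$
We then put $\Psi(\tau,J)=(\eta\circ\nu_{-1})\prod_{j\in J}\kappa_j^{d_j}$.

Write $\rb={\rm Ind}_{{\mathcal G}_E}^{{\mathcal G}_F}\psi$, and let $\psi_0$ be the restriction of $\psi$ to inertia. Our condition on $\det\rb$ says that $\psi$ takes the value $-1$ on a Frobenius element of ${\mathcal G}_E$ fixing $\varpi$. The set $W(\rb)$ of weights of $\rb$ consists of those $\tau$ with $\Psi(\tau,J)=\psi_0$ for some section $J$, see \cite{BDJ}.

Put $B=\{0,\ldots,f-1\}$. Genericity means that, after replacing $\psi$ by its conjugate if necessary, $\psi_0=\Psi(\sigma,B)$ for a weight
$$\sigma={\det}^{u_0}\otimes\bigotimes_{j\in B}(\Sym^{t_j-1})^{\kappa_j}$$
with $1\le t_j\le p-2$ for $0\le j<f-1$ and $2\le t_{f-1}\le p-1$.

\begin{thm}\label{bp} (Breuil, Pa\v{s}k\={u}nas) (a) Among the subrepresentations of the injective envelope of $\bigoplus_{\tau\in W(\rb)}\tau$ over $\Fb[\Gamma]$ in which each $\tau\in W(\rb)$ occurs only once, there is a largest one, $D_0(\rb)$.

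(b) The action of $I$ on $D_0(\rb)^{I_1}$ extends to the normalizer of $I$. The resulting diagrams fall into infinitely many isomorphism classes if $f>1$.

(c) Each of these diagrams is contained in an admissible $G$-representation $\pi$ which is generated by $D_0(\rb)$ and has $K$-socle $\bigoplus_{\tau\in W(\rb)}\tau$. Any such $\pi$ is irreducible and supersingular, and non-isomorphic diagrams give non-isomorphic $\pi$.
\end{thm}

{\sc Proof:} See \cite{BP}, section 1, Proposition 13.1 and Theorems 13.8, 19.8, 19.10.\hfill$\Box$\\

The $\pi$ in (c) are the {\it Breuil--Pa\v{s}k\={u}nas representations} attached to $\rb$.

\subsection{Constituents of symmetric powers}

Extend the $t_j$ to all $j$ by $t_{j+f}=p-t_j$. Then $1\le t_j\le p-1$ for all $j$, and
\begin{gather}t_{i+f-1}\ge2\qquad\mbox{for }i\in B.\label{gen}\end{gather}
Put $r_j=1$ if $j+1\in B$, and $r_j=0$ otherwise. Define
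$$\theta=\psi_0\prod_j\kappa_j^{-r_j},\qquad n_j=t_j-r_j,\qquad a_i=1+\sum_{l=0}^{f-1}n_{i+l}\,p^{f-1-l}.$$
From $n_{j+f}=p-1-n_j$ we get
\begin{gather}1\le a_i\le q,\qquad a_{i+f}=q+1-a_i,\qquad pa_i=(q+1)n_i+a_{i+1}.\label{ai}\end{gather}
For each $i$ there is $u_i\in{\mathbb Z}/(q-1)$ with
\begin{gather}\theta=\nu_{i-1}^{u_i}\,\kappa_{i-1}^{-1}\prod_{j=i}^{i+f-1}\kappa_j^{n_j}.\label{theta}\end{gather}
Indeed, for $i=0$ this is the definition of $\theta$, and replacing $i$ by $i+1$ multiplies $\kappa_{i-1}^{-1}\prod_j\kappa_j^{n_j}$ by $\nu_i^{n_{i+f}}$. With $s_i=u_i+a_i-1$, formula (\ref{theta}) reads
\begin{gather}\theta^{p^i}={\rm id}^{(q+1)s_i-a_i}.\label{theta2}\end{gather}
Comparing (\ref{theta2}) for $i$ and $i+f$ gives $u_{i+f}=s_i$.\\

{\bf Definition:} Put $S_i=(\Sym^{a_i-2}\otimes\det^{u_i})^{\kappa_{i-1}}$. Up to the Frobenius twist, this is the space of sections of an equivariant line bundle on ${\mathbb P}^1$. For $i\in B$ let $\widehat S_i$ be the direct sum of the fibres of this bundle at the points of ${\mathbb P}^1({\mathbb F}_q)$, with the same twist. By (\ref{gen}) we have $0<a_i-2<q-1$. Thus $\widehat S_i$ is a principal series representation of $\Gamma$ containing $S_i$.\\

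Fix $i$ and a section $J$, and assume $i\in J$ or $i\in B$. For $i\le j<i+f$ put $b_j=0$ if $j\in J$ and $b_j=1$ otherwise. Put $b_{i+f}=1+b_i$ and $d_j=n_j+1-b_{j+1}$. Define
$$\tau_i(J)=({\det}^{u_i})^{\kappa_{i-1}}\otimes\bigotimes_{b_j=0}(\Sym^{d_j-1})^{\kappa_j}\otimes\bigotimes_{b_j=1}({\det}^{d_j}\otimes\Sym^{p-d_j-1})^{\kappa_j},$$
where $i\le j<i+f$. This is a weight or zero. We use two standard facts.

First, the constituents of $S_i$, counted with multiplicity, are the non-zero $\tau_i(J)$ with $i\in J$. This follows by iterating the identity of Weyl characters
$$\Sym^{m+pm'}=\Sym^m\cdot(\Sym^{m'})^{(p)}+{\det}^{m+1}\cdot\Sym^{p-2-m}\cdot(\Sym^{m'-1})^{(p)}.$$

Second, for $i\in B$ the representation $\widehat S_i$ is multiplicity free, and its constituents are all the non-zero $\tau_i(J)$. Its subrepresentation with cosocle $\tau_i(J')$ has $\tau_i(J)$ as a constituent if and only if $b_j\le b'_j$ for all $j$. See \cite{BS}, or \cite{BP} Lemma 2.2 and Theorem 2.4.

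\begin{lem}\label{weights} If $i\in B$ then $\sigma=\tau_i(B)$ occurs once in $S_i$, and no other element of $W(\rb)$ occurs. If $i\notin B$ then no element of $W(\rb)$ occurs in $S_i$.
\end{lem}

{\sc Proof:} We have $\nu_j^{d_j}\kappa_{j+f}^{p-d_j}=\kappa_j^{d_j}\kappa_{j+f-1}$. Hence, if $\tau_i(J)\neq0$, formula (\ref{theta}) gives
\begin{gather}\Psi(\tau_i(J),J)=\theta\,\kappa_{i-1}\prod_{j=i}^{i+f-1}\kappa_j^{1-b_{j+1}}\kappa_{j+f-1}^{b_j}=\theta\prod_{j\in(J-\{i+f\})\cup\{i\}}\kappa_{j-1}.\label{psi}\end{gather}
In the last step the two factors involving $b_i$ cancel.

Now let $i\in J$. Put $r'_j=1$ if $j+1\in J$, and $r'_j=0$ otherwise. Then $\Psi(\tau_i(J),J)=\theta\prod_j\kappa_j^{r'_j}$, and for $j\in J$ the $j$-th tensor factor of $\tau_i(J)$ has dimension $n_j+r'_j$. For $J=B$ these two statements show $\tau_i(B)=\sigma$.

Conversely, suppose $\Psi(\tau_i(J),J'')=\psi_0$ for some section $J''$. Dividing by $\Psi(\tau_i(J),J)$ we obtain
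$$\prod_j\kappa_j^{r_j-r'_j}\prod_{j\in J-J''}(\kappa_j/\kappa_{j+f})^{n_j+r'_j}=1.$$
Let $c_j$ be the exponent of $\kappa_j$ on the left. For $j\in J-J''$ we have $c_j=t_j=-c_{j+f}$. For the remaining indices $c_j=r_j-r'_j$. So $|c_j|\le p-1$ and $c_{j+f}=-c_j$ for all $j$. The integer $\sum_{j=0}^{2f-1}c_jp^{2f-1-j}$ is divisible by $Q-1$ and has absolute value less than $Q-1$. It therefore vanishes, and so do all the $c_j$. This forces $J=J''$ and $r=r'$, i.e. $J=B$.\hfill$\Box$\\

\begin{lem}\label{kill} For $i\in B$, every $\Gamma$-equivariant map $\phi:\widehat S_i\to D_0(\rb)$ vanishes on $S_i$.
\end{lem}

{\sc Proof:} Put $B'=(B-\{i\})\cup\{i+f\}$ and $\sigma'=\tau_i(B')$. For the section $B$ we have $d_j=t_j$ for all $i\le j<i+f$. Passing to $B'$ lowers $d_{i+f-1}$ by one and leaves the other $d_j$ unchanged. So $\sigma'\ne0$ by (\ref{gen}). Formula (\ref{psi}) gives $\Psi(\sigma',B')=\psi_0$, hence $\sigma'\in W(\rb)$.

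Suppose $\phi(S_i)\ne0$. Its socle consists of weights of $\rb$, so it is $\sigma$ by Lemma \ref{weights}. As $\widehat S_i$ is multiplicity free, $\sigma$ does not occur in $\ker\phi$. Let $S'\subset\widehat S_i$ be the subrepresentation with cosocle $\sigma'$. It has $\sigma$ as a constituent. Hence $\phi(S')$ is reducible with cosocle $\sigma'$. Thus $\sigma'$ occurs in $D_0(\rb)$ outside the socle, contrary to Theorem \ref{bp} (a).\hfill$\Box$\\

\section{The first covering}

In this section the pair $(\theta,\psi)$ is converted into a cycle of $2f$ line bundles on the formal half plane. Their restrictions to a single component define $M$.

\subsection{The line bundles $L_i$}

Let $X$ be the semistable formal model over $\cO_E$ of Drinfeld's half plane $\Omega_E$. Its special fibre is a union of projective lines $P_v$, indexed by the vertices of the Bruhat--Tits tree. Let $Z_0$ and $Z_1$ be the unions of the $P_v$ for $v$ even and $v$ odd, so that ${\rm div}(p)=Z_0+Z_1$. Let $P\subset Z_0$ be the component stable under $K$. Put $P'=g_0P$, and let $z_0$ be the node $P\cap P'$. Let $G^+\subset G$ be the subgroup of elements whose determinant has even valuation.

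We identify $P$ with the space of lines in $k^2$. Let $x,y$ be the coordinates on $k^2$ and put $\Delta=xy^q-x^qy$. The group $\Gamma$ acts on $\Delta$ through $\det^{-1}$. Let $Y\to P$ be the smooth compactification of the Drinfeld curve
$$\Delta^{q-1}=-1.$$
We let $k^\times$ act on $x,y$ through the identity character.

The space ${\mathcal M}$ is defined over $F$ by means of its canonical Weil descent datum. Over $E$ it is the disjoint union of two coverings of $\Omega_E$, which are interchanged by $g_0$. Let $\Sigma$ be one of them.

\begin{thm}\label{dr} (Drinfeld, Teitelbaum) The map $\Sigma\to\Omega_E$ is a $G^+$-equivariant Galois covering. Its group can be identified with $k^\times$ so that the following hold.

(a) The power bounded functions on which $k^\times$ acts by ${\rm id}^{-1}$ form a line bundle on $X$. Its local generators have valuation $\frac1{Q-1}$ along $Z_0$ and $\frac q{Q-1}$ along $Z_1$.

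(b) Over $E(\varpi)$, the part of $\Sigma$ above $P-P({\mathbb F}_q)$ has good reduction. The reduction is $K\times k^\times$-equivariantly isomorphic to the curve $\Delta^{q-1}=-1$.
\end{thm}

{\sc Proof:} The covering parametrizes the non-zero points of the special formal module which are killed by a uniformizer of the quaternion order, see \cite{Dr}, \cite{BC}. Both statements are read off from Raynaud's equations \cite{Ra} for this group scheme, see \cite{Te} and \cite{Wa}.

Since we work over $E$, we check the constant $c$ in the equation $\Delta^{q-1}=c$. Over a point of $\Omega(E)$ reducing to $P-P({\mathbb F}_q)$, the formal module is induced from the Lubin--Tate module of $E$ for the uniformizer $p$. The Frobenius endomorphism of the latter is $p$, and its $p$-torsion is rational over $E(\varpi)$. So the points of $\Sigma$ above this point are rational over $E(\varpi)$, and the curve has a point $(x,y)\in k^2$. For such a point $\Delta^q=-\Delta$. Hence $c=-1$.\hfill$\Box$\\

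{\bf Remark:} There are two customary identifications of $G$ with the group of quasi-isogenies, which differ by $g\mapsto{}^tg^{-1}$. Statement (b) fixes our choice.\\

Choose $\xi$ with $\xi^{Q-1}=-1$ and put $E'=E(\varpi,\xi)$. Then ${\mathcal G}_E$ acts through $\psi$ on $\xi\varpi^h$ for a suitable integer $h$. The covering $\Sigma'=\Sigma_{E'}\to\Omega_E$ has the abelian Galois group $T=k^\times\times{\rm Gal}(E'/E)$, whose order is prime to $p$. Put $\chi=(\theta,\psi):T\to k^\times$, and denote its Teichm\"uller lift by the same letter.

Let $\cA$ be the normalization of $\cO_X$ in $\Sigma'$. Let $L_i\subset\cA$ be the eigensheaf for $\chi^{p^i}$. It is reflexive of rank one, hence a line bundle. For a function on $\Sigma'$ let $v_0$ and $v_1$ denote the minima of its valuations along the components above $Z_0$ and $Z_1$, normalized by $v_0(p)=v_1(p)=1$. Put
$$\alpha_i=\sum_{l\ge0}r_{i+l}\,p^{-l-1},\qquad\beta_i=\sum_{l\ge0}t_{i+l}\,p^{-l-1},\qquad\epsilon=\frac1{p-1}.$$
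Since $r_{j+f}=1-r_j$ and $t_{j+f}=p-t_j$, we have
\begin{gather}0<\alpha_i<\epsilon<\beta_i<1,\qquad p\alpha_i=r_i+\alpha_{i+1},\qquad p\beta_i=t_i+\beta_{i+1}.\label{ab}\end{gather}

\begin{lem}\label{val} The local generators of $L_i$ satisfy $v_0=\alpha_i$ and $v_1=\beta_i$.
\end{lem}

{\sc Proof:} Write $\theta={\rm id}^n$. By Theorem \ref{dr} (a), the sections of $L_0[1/p]$ have $v_0\equiv\frac{h-n}{Q-1}$ and $v_1-v_0\equiv\frac{-n}{q+1}$ modulo ${\mathbb Z}$. The first number is congruent to $\alpha_0$, because ${\rm id}^{h-n}=\prod_j\kappa_j^{r_j}$. By (\ref{theta2}) the second is congruent to $\frac{a_0}{q+1}$, and (\ref{ai}) shows $\frac{a_i}{q+1}=\beta_i-\alpha_i$. Multiplying by $p^i$ gives the congruences for $L_i$. The valuations of a generator lie in $[0,1)$.\hfill$\Box$\\

The $\alpha_i$ are pairwise distinct, hence so are the $\chi^{p^i}$. Let $e\in{\mathbb Z}_p[T]$ be the sum of the corresponding idempotents. Then $e\cA=\bigoplus_iL_i$, and $\chi$ identifies $e{\mathbb Z}_p[T]$ with $\cO_E$. {\it Unless stated otherwise, $\cO_E$ and $k$ act through this identification.} All $T$-equivariant additive maps are then linear. On $L_i/p$ this action differs from the action of $\cO_X$ by the twist $\kappa_{i-1}$.

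For a section $\ell$ of $L_i$ let $\overline\ell$ be the reduction of $\ell/\varpi^{(Q-1)\alpha_i}$. It is a function on $Y\otimes k(\xi)$.

\begin{lem}\label{bundles} (a) The map $\ell\mapsto\overline\ell$ identifies $L_i|_P$ with $\xi^{p^i}$ times the $\theta^{p^i}$-eigensheaf of $\cO_Y$. We have $H^0(P,L_i)=0$ and $H^1(P,L_i)^\vee\cong S_i$.

(b) We have $H^0(P',L_i(-Z_0))=0$. For $i\notin B$ consider the boundary map
\begin{gather}\bigoplus_{z\in P'\cap Z_0}L_i|_z\longrightarrow H^1(P',L_i(-Z_0)).\label{bdry}\end{gather}
After transport by $g_0$, its dual is the inclusion $S_{i+f}\subset\widehat S_{i+f}$.
\end{lem}

{\sc Proof:} (a) Away from the nodes the first claim follows from Theorem \ref{dr} (b). If $\ell$ generates $L_i$ at a node, then $\overline\ell$ vanishes there to the order $\beta_i-\alpha_i\in(0,1)$, measured on $P$. So it generates the eigensheaf. By (\ref{theta2}) this eigensheaf is $\cO(-a_i)\Delta^{s_i}$. Now use Serre duality, with $\Omega^1_P=\cO(-2)\otimes\det^{-1}$ and $H^0(P,\cO(m))=\Sym^m\otimes\det^{-m}$.

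(b) By Lemma \ref{val} the degree of $L_i$ on $P'$ is $(q+1)(\beta_i-\alpha_i)=a_i$. So $L_i(-Z_0)$ has negative degree there. By Serre duality, the dual of (\ref{bdry}) evaluates the sections of $\Omega^1_{P'}\otimes L_i^{-1}(Z_0)$ at the $q+1$ nodes. This bundle has degree $q-1-a_i$, and its fibre at $z_0$ is $L_i^{-1}|_{z_0}$. By (a), ${\rm diag}(a,d)\in I$ acts on this fibre by $a^{s_i-a_i}d^{s_i}$ with respect to the $\cO_X$-structure. Conjugation by $g_0$ interchanges $a$ and $d$. The transported bundle on $P$ is therefore $\cO(q-1-a_i)\otimes\det^{s_i-a_i}$. Its space of sections is $\Sym^{q-1-a_i}\otimes\det^{s_i}$. Finally, $q-1-a_i=a_{i+f}-2$ and $s_i=u_{i+f}$.\hfill$\Box$\\

\subsection{The representation $M$}

Let $W_N(L_i)$ be the sheaf on $P$ of Witt vectors $(w_0,\ldots,w_{N-1})$ of functions on $Y\otimes k(\xi)$ with $w_l\in L_{i+l}|_P$. It is the product of the Teichm\"uller vector $[\xi^{p^i}]$ with an eigensheaf of $W_N\cO_Y$. The Frobenius $\sF$ raises the index $i$ by one, and the Verschiebung $\sV$ lowers it by one.

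For $i\in B$ let $i^+=i+N_i$ be the next element of $B$ in the cyclic order. Thus $N_i=1$ for $i<f-1$, and $N_{f-1}=f+1$. Define
$$\Phi:\bigoplus_{i\in B}W_{N_i}(L_i)\longrightarrow\bigoplus_{i\in B}W_{N_i}(L_{i+1}),\qquad\Phi(w)^{(i)}=\sF w^{(i)}-\sV^{N_i-1}[w^{(i^+)}_0].$$

This map of sheaves is injective. Indeed, let $\Phi(w)=0$. As $N_{f-1}\ge2$ we get $w_0^{(f-1)}=0$. Moreover $w_0^{(i^+)}=0$ implies $w^{(i)}=0$. Going backwards around the cycle gives $w=0$.\\

{\bf Definition:} Put $M=H^0(P,{\rm coker}\,\Phi)$. By Lemma \ref{bundles} (a) this is the kernel of the map induced by $\Phi$ on $H^1$. It is a finite $\cO_E[\Gamma]$-module.\\

\begin{pro}\label{M} The weight $\sigma$ occurs exactly once in $M^\vee$, and no other element of $W(\rb)$ occurs.
\end{pro}

{\sc Proof:} The constituents of $M^\vee$ are among those of the $S_j$. So the second claim follows from Lemma \ref{weights}.

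Let $\mathsf h$ be the functor of homomorphisms from the projective envelope of $\sigma^\vee$ over $\cO_E[\Gamma]$. It is exact, and the length of $\mathsf h(N)$ is the multiplicity of $\sigma^\vee$ in $N$. Put
$${\mathbb D}_j=\mathsf h\big(\varprojlim_NH^1(P,W_N(L_j))\big).$$
This is a finite free $\cO_E$-module, since $H^1(Y,W\cO_Y)$ is finite free \cite{Se}. We have $\mathsf h(H^1(P,W_N(L_j)))={\mathbb D}_j/\sV^N{\mathbb D}_{j+N}$. By Lemmas \ref{weights} and \ref{bundles}, the cokernel of $\sV:{\mathbb D}_{j+1}\to{\mathbb D}_j$ has length one if $j\in B$, and vanishes otherwise.

The affine curve $\Delta^{q-1}=-1$ has $(q^2-1)(q^2-q)$ points over $k$. So each of the $q-1$ components of $Y$ has $q^3+1$ points. These components have genus $q(q-1)/2$, so they attain the Weil bound. Hence the Frobenius endomorphism of their Jacobians is $-q$. Since $[\xi^Q]=-[\xi]$, we obtain
\begin{gather}\sF^{2f}=q=\sV^{2f}\qquad\mbox{on }{\mathbb D}_j.\label{frob}\end{gather}
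The cokernel of $\sV^{2f}$ has length $|B|=f$. Therefore each ${\mathbb D}_j$ has rank one.

It follows for $i\in B$ that $\sV^{N_i-1}:{\mathbb D}_{i^+}\to{\mathbb D}_{i+1}$ is bijective and that $\sV^{N_i}{\mathbb D}_{i^+}=p{\mathbb D}_i$. Thus $\gamma_i=p\sV^{-N_i}$ is an isomorphism ${\mathbb D}_i\to{\mathbb D}_{i^+}$, and $\sF=\sV^{N_i-1}\gamma_i$ on ${\mathbb D}_i$. Identifying the $i$-th summand of the target by means of $\sV^{N_i-1}$, the map $\mathsf h(H^1(\Phi))$ becomes
$$\bigoplus_{i\in B}{\mathbb D}_i/p\longrightarrow\bigoplus_{i\in B}{\mathbb D}_{i^+}/p,\qquad(m_i)_i\mapsto(\gamma_im_i-m_{i^+})_i.$$
The composite of the $\gamma_i$ around the cycle is $q\sV^{-2f}$, which is the identity by (\ref{frob}). So the kernel has length one.\hfill$\Box$\\

\section{Principal units}

Here we compute the sheaf on $X$ whose global sections are the cohomology classes we are interested in.

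\subsection{Kummer theory}

Let $H\subset H^1_{\rm\acute et}(\Sigma_C,k(1))$ be the subspace on which ${\mathcal G}_E$ acts by $\psi$ and $k^\times$ acts by $\theta$. It carries the inverse limit topology for the restrictions to quasi-compact open subsets, whose cohomology is taken to be discrete. We define $\Pi(\rb)_\theta$ as the dual of the $\theta$-eigenspace of the multiplicity space of $\rb$. Frobenius reciprocity and ${\mathcal M}_E=\Sigma\sqcup g_0\Sigma$ give
\begin{gather}\Pi(\rb)_\theta={\rm Ind}_{G^+}^GH^\vee.\label{induced}\end{gather}
For $c\ge0$ let $\cA^{>c}\subset\cA$ be the ideal defined by $v_0>c$ and $v_1>c$. The sheaf $1+\cA^{>0}$ is a ${\mathbb Z}_p[T]$-module, and we put
$$\cU=e(1+\cA^{>0}).$$

\begin{lem}\label{kummer} There is a $G^+$-equivariant topological isomorphism $H\cong H^0(X,\cU/\cU^p)$.
\end{lem}

{\sc Proof:} For $U\subset X$ open, let $\Sigma_U$ and $\Sigma'_U$ be the preimages of its generic fibre. The subgroup of order $q+1$ of $k^\times$ preserves each component of $Y$. The same holds at every vertex, so it preserves each geometric component of $\Sigma_U$. By (\ref{theta2}) the character $\theta$ is non-trivial on this subgroup. Hence the $\theta$-part of $H^0$ vanishes for all $U$.

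It follows that $U\mapsto eH^1(\Sigma'_U,\mu_p)$ is a sheaf. It also follows, from the Hochschild--Serre spectral sequence, that for quasi-compact $U$ its value is the $(\theta,\psi)$-eigenspace of $H^1(\Sigma_{U,C},k(1))$. Passing to the limit over $U$ we see that its group of global sections is $H$.

For affine $U$ put $A=\cA(U)[1/p]$. We have the Kummer sequence
$$0\longrightarrow A^\times/A^{\times p}\longrightarrow H^1(\Sigma'_U,\mu_p)\longrightarrow{\rm Pic}(A)[p]\longrightarrow0.$$
The last term has trivial stalks. Indeed, a stalk of $\cA$ is a semilocal ring, tamely ramified along $Z_0+Z_1$. By Abhyankar's lemma it becomes regular after adjoining $(Q-1)$-th roots of the local equations of $Z_0$ and $Z_1$ and normalizing. Taking norms, we see that after inverting $p$ its Picard group is killed by an integer prime to $p$.

Next, $A^\times/(1+\cA^{>0}(U))$ embeds into a product of groups ${\mathcal E}^\times/(1+{\mathfrak m}_{\mathcal E})$, where the ${\mathcal E}$ are the valued fields at the generic points of the special fibre. So it has a finite filtration such that on each graded piece the inertia subgroup in $T$ of either $Z_0$ or $Z_1$ acts trivially. As $\alpha_0,\beta_0\notin{\mathbb Z}$, the character $\chi$ is non-trivial on both subgroups. Hence $e$ kills the kernel and the cokernel of $p$ on this quotient. This gives $e(A^\times/A^{\times p})=\cU(U)/\cU(U)^p$.\hfill$\Box$\\

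\subsection{Artin--Hasse coordinates}

Let $\AH(x)=\exp(\sum_{l\ge0}x^{p^l}/p^l)\in{\mathbb Z}_p[[x]]$. Recall that $(x_l)_l\mapsto\prod_l\AH(x_l)$ turns sums of Witt vectors into products. In particular,
\begin{gather}\AH(x)\AH(y)=\AH(x+y)\prod_{l\ge1}\AH(c_l(x,y))\label{carry}\end{gather}
with integral homogeneous polynomials $c_l$ of degree $p^l$.

\begin{lem}\label{coord} (a) The map $(x_i)_i\mapsto\prod_i\AH(x_i)$ is a bijection $\bigoplus_iL_i\to\cU$. Two sections of $\cU$ are congruent modulo $\cA^{>c}$ if and only if their coordinates $x_i$ are.

(b) The coordinate $x_i$, taken modulo $L_i(-r_{i-1}Z_0-t_{i-1}Z_1)$, is a homomorphism on $\cU$.
\end{lem}

{\sc Proof:} (a) Write $e=\sum_{t\in T}e_tt$. For a variable $x$ we have $\prod_t\AH(\chi(t)^{p^i}x)^{e_t}=\AH(x)$, as one sees by taking logarithms. So $\AH(L_i)\subset\cU$. If the $x_i-x_i'$ have valuations at least $c>0$, then the quotient of the two products is congruent to $1+\sum_i(x_i-x'_i)$ modulo $\cA^{>c}$. The valuations are discrete and $e\cA=\bigoplus_iL_i$. So both claims follow by successive approximation.

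(b) The coordinates of a product are found by repeated application of (\ref{carry}). This process converges, as the degrees of the new terms tend to infinity. Each correction to the sum of the $i$-th coordinates is a homogeneous polynomial of degree $p^l$ in sections of $L_{i-l}$, for some $l\ge1$. By (\ref{ab}) it has $v_0\ge p\alpha_{i-1}=r_{i-1}+\alpha_i$ and $v_1\ge p\beta_{i-1}=t_{i-1}+\beta_i$.\hfill$\Box$\\

In particular, $x_i$ modulo $L_i(-Z_1)$ is a homomorphism for all $i$, and $x_i$ modulo $pL_i$ is a homomorphism for $i\in B$. Both kill $\cU^p$. Let $\cF\subset\cU/\cU^p$ be the subsheaf defined by $x_i\in pL_i$ for all $i\in B$. The sheaf $L_i/p$ is an extension of $L_i|_{Z_0}$ by $L_i(-Z_0)|_{Z_1}$, so it has no global sections by Lemma \ref{bundles}. Therefore
\begin{gather}H=H^0(X,\cF).\label{HF}\end{gather}
Let $\cQ$ be the $G^+$-equivariant sheaf on $Z_0$ whose restriction to $P$ is ${\rm coker}\,\Phi$, and put
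$$\cK=\bigoplus_{j\notin B}L_j(-Z_0)/pL_j(-Z_0).$$

\begin{pro}\label{seq} There is a $G^+$-equivariant exact sequence of sheaves
$$0\longrightarrow\cK\stackrel{\AH}{\longrightarrow}\cF\longrightarrow\cQ\longrightarrow0.$$
In particular, $M$ is killed by $p$.
\end{pro}

{\sc Proof:} By (\ref{ab}) we have $e\cA^{>\epsilon}=\bigoplus_iL_i(-Z_0)$ and $e\cA^{>p\epsilon}=\bigoplus_ipL_i(-Z_0)$. Put $\cN=e(1+\cA^{>p\epsilon})$. The logarithm shows that $\cN$ is the sheaf of $p$-th powers of $e(1+\cA^{>\epsilon})$. Let ${\mathcal S}\subset\cU/\cN$ be the preimage of $\cF$. We proceed in three steps.

(1) {\it The group law on ${\mathcal S}$.} Let $i\in B$ and $N=N_i$. Let ${\mathcal V}_i$ be the sheaf of Witt vectors $(x_{i+1},\ldots,x_{i+N})$ over $\cA$ with $x_{i+l}\in L_{i+l}$ and $x_{i+N}\in pL_{i+N}$. By (\ref{ab}),
\begin{gather}p^l\alpha_i=\alpha_{i+l}\quad\mbox{for }0\le l<N,\qquad p^N\alpha_i=1+\alpha_{i+N}.\label{run}\end{gather}
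So the components satisfy $v_0(x_{i+l})\ge p^l\alpha_i$ and $v_1(x_{i+l})>\epsilon$.

Extend two such vectors by zeros and add them. The addition polynomials are isobaric, and their non-linear terms have degree at least $p$. Hence the non-linear terms in position $i+l$ lie in $L_{i+l}$ and satisfy $v_0\ge p^l\alpha_i$ and $v_1>p\epsilon$. For $l=N$ they therefore lie in $pL_{i+N}$, and for $l>N$ they lie in $\cA^{>p\epsilon}$. This shows that ${\mathcal V}_i$ is a subgroup of $W_N(\cA)$, and that $\AH$ defines a homomorphism ${\mathcal V}_i\to{\mathcal S}$.

Each index occurs in exactly one ${\mathcal V}_i$. By Lemma \ref{coord} (a), the sheaf ${\mathcal S}$ is thus the quotient of $\bigoplus_{i\in B}{\mathcal V}_i$ by the vectors with all components in $\cA^{>p\epsilon}$.

(2) {\it Reduction along $P$.} Multiply a vector in ${\mathcal V}_i$ by the Teichm\"uller vector of $\varpi^{-(Q-1)p\alpha_i}$ and reduce. By (\ref{run}) the result is
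$$\big(\overline{x}_{i+1},\ldots,\overline{x}_{i+N-1},\overline{-x_{i+N}/p}\big)\in W_N(L_{i+1}).$$
We obtain a surjective homomorphism ${\rm red}:{\mathcal S}\to\bigoplus_{i\in B}W_{N_i}(L_{i+1})$, and similarly along every component of $Z_0$. The common kernel of these maps is given by $x_j\in L_j(-Z_0)$ for $j\notin B$ and $x_j\in pL_j(-Z_0)$ for $j\in B$. On this kernel the terms $c_l$ in (\ref{carry}) lie in $\cA^{>p\epsilon}$. So $\AH$ identifies it with the additive sheaf $\cK$.

(3) {\it The $p$-th powers.} For $x\in L_j$ we have
$$\AH(x)^p=\exp(px)\AH(x^p)\equiv\AH(px)\AH(x^p)\quad\mbox{modulo }\cN.$$
Write $j=i+l$ with $i\in B$ and $0\le l<N_i$. Then ${\rm red}$ sends $\AH(x^p)$ to $\sV^l[\overline x^p]$ in the summand $i$. It kills $\AH(px)$ if $j\notin B$. If $j=m^+$ with $m\in B$, it sends $\AH(px)$ to $-\sV^{N_m-1}[\overline x]$ in the summand $m$. For $u=\prod_j\AH(x_j)$ we conclude
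$${\rm red}(u^p)=\Phi(w)\qquad\mbox{with}\quad w^{(i)}=(\overline x_i,\ldots,\overline x_{i+N_i-1}).$$
So ${\rm red}$ maps $\cU^p/\cN$ onto the image of $\Phi$.

Suppose that $u^p$ lies in $\cK$. Since $\Phi$ is injective, all $x_j$ then lie in $L_j(-Z_0)$, and hence $u^p\in\cN$. Thus $\cU^p/\cN$ meets $\cK$ trivially. Dividing ${\mathcal S}$ by $\cU^p/\cN$ gives the sequence.\hfill$\Box$\\

\section{The presentation and its quotients}

\subsection{The presentation}

By (\ref{HF}), Proposition \ref{seq} and $H^0(X,\cK)=0$ we have an exact sequence
\begin{gather}0\longrightarrow H\longrightarrow\prod_{v\ {\rm even}}M_v\stackrel{\delta}{\longrightarrow}H^1(X,\cK),\label{les}\end{gather}
where the $M_v$ are the translates of $M$. The $j$-th summand of $\cK$ is an extension of $L_j(-Z_0)|_{Z_1}$ by $L_j|_{Z_0}$, the latter embedded through multiplication by $p$. By Lemma \ref{bundles} this yields an exact sequence
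\begin{gather}0\to\bigoplus_{j\notin B}\prod_{v\ {\rm even}}H^1(P_v,L_j)\to H^1(X,\cK)\to\bigoplus_{j\notin B}\prod_{v\ {\rm odd}}H^1(P_v,L_j(-Z_0))\to0.\label{K}\end{gather}

\begin{lem}\label{top} The sequences (\ref{les}) and (\ref{K}) are exact sequences of profinite groups.
\end{lem}

{\sc Proof:} Consider the finite subtrees which contain an odd vertex and all neighbours of each of their even vertices. Let $X'$ be the union of the $P_v$ belonging to such a subtree. Then $H^0(X',\cK|_{X'})=0$, and $H^1(X',\cK|_{X'})$ sits in the analog of (\ref{K}) with finite products. So $H^1(X,\cK)$ is the inverse limit of these finite groups, and (\ref{K}) is a sequence of profinite groups.

Suppose that $m\in\prod_vM_v$ vanishes on the finitely many components meeting $X'$. Then $\delta(m)$ restricts to zero on $X'$. Hence $\delta$ is continuous. If moreover $m$ comes from $s\in H$, then $s$ is a section of $\cK$ near $X'$, so it vanishes on the interior of $X'$. These interiors exhaust $X$. Conversely, the image of $s$ in $M_v$ depends only on $s$ near $P_v$. So $H$ carries the topology induced from $\prod_vM_v$.\hfill$\Box$\\

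The following is Theorem B, with an additional statement on the relations.

\begin{thm}\label{pres} There are exact sequences of smooth $G$-representations
$$R\stackrel{\partial}{\longrightarrow}\ind_K^GM^\vee\longrightarrow\Pi(\rb)_\theta\longrightarrow0,$$
$$0\longrightarrow\bigoplus_{i\in B}\ind_K^GS_i\longrightarrow R\longrightarrow\bigoplus_{j\notin B}\ind_K^GS_j\longrightarrow0.$$
For $i\in B$, the restriction of $\partial$ to $S_i$ extends to a $K$-equivariant map $\widehat S_i\to\ind_K^GM^\vee$. The image of this map is generated over $K$ by $g_0m_i$, for a vector $m_i\in(M^\vee)^{I_1}$.
\end{thm}

{\sc Proof:} The group $G^+$ acts transitively on the even vertices and on the odd vertices. Dualize (\ref{les}) and (\ref{K}), and induce from $G^+$ to $G$. By (\ref{induced}) and Lemma \ref{bundles} this gives the two sequences. The odd vertices contribute the $S_{j+f}$ with $j\notin B$.

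Let $j=i+f$ with $i\in B$. By Lemma \ref{coord} (b), the coordinate $x_j$ defines a homomorphism $\cF\to L_j|_{Z_1}$. It fits into a commutative diagram
$$\begin{array}{ccccccccc}0&\to&\cK&\to&\cF&\to&\cQ&\to&0\\&&\downarrow&&\downarrow&&\downarrow\\0&\to&L_j(-Z_0)|_{Z_1}&\to&L_j|_{Z_1}&\to&L_j|_{Z_0\cap Z_1}&\to&0\end{array}$$
whose left vertical arrow is the projection. Hence the component of $\delta$ in $H^1(P',L_j(-Z_0))$ factors through the map (\ref{bdry}). Its coordinate at the node $z_0$ is given by an $I$-equivariant map $M\to L_j|_{z_0}$. The dual of this map is a vector $m_i\in M^\vee$ fixed by $I_1$. Now transport by $g_0$ and apply Lemma \ref{bundles} (b).\hfill$\Box$\\

\subsection{The quotients}

{\sc Proof of Theorem A:} Let $\pi$ be as in Theorem \ref{bp} (c). We extend scalars to $\Fb$ throughout.

Divide $M^\vee$ by its largest subrepresentation in which $\sigma$ does not occur. By Proposition \ref{M} the quotient has socle $\sigma$, and none of its other constituents belongs to $W(\rb)$. By Theorem \ref{bp} (a) it embeds into $D_0(\rb)$. We thus have a non-zero $K$-equivariant map $M^\vee\to D_0(\rb)\subset\pi$. It extends to a $G$-equivariant map
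$$\phi:\ind_K^GM^\vee\longrightarrow\pi.$$

We claim $\phi\circ\partial=0$. Let $i\in B$. The vector $\phi(m_i)$ lies in $D_0(\rb)^{I_1}$. This subspace of $\pi$ is stable under $g_0$, whichever diagram was chosen. So $\phi(g_0m_i)$ lies in $D_0(\rb)$. By Theorem \ref{pres}, the restriction of $\phi\circ\partial$ to $S_i$ therefore extends to a map $\widehat S_i\to D_0(\rb)$. By Lemma \ref{kill} this restriction is zero.

Thus $\phi\circ\partial$ factors through $\bigoplus_{j\notin B}\ind_K^GS_j$. For $j\notin B$, Lemma \ref{weights} shows that no constituent of $S_j$ occurs in the $K$-socle of $\pi$. So $\Hom_K(S_j,\pi)=0$, and the claim follows.

Hence $\phi$ factors through $\Pi(\rb)_\theta$. It is surjective because $\pi$ is irreducible. Finally, $\Hom_G(\Pi(\rb)_\theta,\pi)$ is a subspace of $\Hom_K(M^\vee,\pi)$. By Proposition \ref{M}, the dimension of the latter is at most $\dim\Hom_K(\sigma,\pi)=1$.\hfill$\Box$\\

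{\sc Proof of Corollary C:} By Theorem \ref{bp} there are infinitely many pairwise non-isomorphic Breuil--Pa\v{s}k\={u}nas representations $\pi_1,\pi_2,\ldots$ attached to $\rb$. By Theorem A, the representation $\Pi(\rb)\otimes_k\Fb$ maps onto each of them, hence onto $\pi_1\oplus\ldots\oplus\pi_n$ for every $n$. The kernels form an infinite strictly decreasing chain of subrepresentations. An admissible representation has no such chain, since its dual is a noetherian module over the Iwasawa algebra of $K$.\hfill$\Box$\\

{\bf Remarks:} (a) For the existence of a non-zero map $\Pi(\rb)_\theta\to\pi$ we used neither the irreducibility nor the admissibility of $\pi$. It suffices that all weights in the $K$-socle of $\pi$ belong to $W(\rb)$, and that $\pi$ contains a non-zero direct sum $D$ of copies of $D_0(\rb)$ with $g_0D^{I_1}=D^{I_1}$. Infinite sums, as in Le's construction \cite{Le} of non-admissible irreducible representations, are allowed.

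(b) The cohomology also detects the determinant of $\rb$. Suppose that $\psi$ is twisted by an unramified character so as to take a value $\lambda\in k^\times-\{-1\}$ on a Frobenius element fixing $\varpi$. Everything above then applies with $\xi^{Q-1}=\lambda$, except that in (\ref{frob}) the operator $\sF^{2f}$ becomes $-\lambda q$. So $\sigma$ no longer occurs in $M^\vee$, and $\Hom_G(\Pi(\rb)_\theta,\pi)=0$ for this twist.

\end{document}
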